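\documentclass[11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[sc]{mathpazo}
\usepackage{microtype}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\sltwo}{\mathfrak{sl}_2}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\IH}{\mathrm{IH}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\End}{End}
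\DeclareMathOperator{\Hilb}{Hilb}

\title{Binomial Growth for Flats of Matroids:\\ The Sharp Form of the Top-Heavy Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $W_k$ be the number of flats of rank $k$ in a matroid of rank $r$. The top-heavy theorem, conjectured by Dowling and Wilson, says that $W_k\leq W_j$ for $k\leq j\leq r-k$. We prove that in the same range $W_k/\binom{r}{k}\leq W_j/\binom{r}{j}$. More precisely, we determine all affine inequalities between two of the numbers $W_k$, and all homogeneous linear inequalities among the rank counts of an upward closed family of flats. These results come from one structure theorem: the rank counts of any such family are a sum of rank counts of upward closed families in Boolean lattices centered at $r/2$.
\end{abstract}

\section{Introduction}\label{sec:intro}

A finite configuration of points spans certain lines, planes, and higher dimensional subspaces. In a matroid these are the flats. The number $W_k$ of flats of rank $k$ is called a Whitney number of the second kind. Rota \cite{Rot71} conjectured that the sequence $W_0,\dots,W_r$ of a matroid of rank $r$ is unimodal. Mason \cite{Mas72} conjectured that it is ultra log-concave, and made the same conjecture for the numbers of independent sets of each size.

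For independent sets, Mason's conjecture was proved by Anari, Liu, Oveis Gharan, and Vinzant \cite{ALOV24} and by Br\"and\'en and Huh \cite{BH20}. For flats, Dong, Liu, and Mao \cite{DLM26} proved the inequality at $k=2$. In general, however, the Whitney numbers need not be log-concave \cite{Lar26} or even unimodal \cite{DLLW26}. So the question behind these conjectures remains: which inequalities do the numbers $W_k$ satisfy? Two families of linear inequalities are known in every rank.

\begin{theorem}[\cite{DW74,BHMPW20}]\label{thm:known}
For a matroid of rank $r$,
\begin{enumerate}[label=\textup{(\roman*)}]
\item\label{known:i} $W_j\geq \binom{r}{j}+\binom{r-2}{j-1}(W_1-r)$ for $1\leq j\leq r-1$ \textup{(lower bound theorem)},
\item\label{known:ii} $W_j\geq W_k$ for $0\leq k\leq j\leq r-k$ \textup{(top-heavy theorem)}.
\end{enumerate}
\end{theorem}

Both extend the theorem of de Bruijn and Erd\H{o}s \cite{dBE48} that noncollinear points span at least as many lines as there are points. Dowling and Wilson proved \ref{known:i}, and \ref{known:ii} is known as their top-heavy conjecture \cite{DW74,DW75}. It was proved by Huh and Wang \cite{HW17} for representable matroids, and by Braden, Huh, Matherne, Proudfoot, and Wang \cite{BHMPW20} in general. The top-heavy theorem says that the Whitney numbers increase up to the middle rank, but not how fast. We find the exact rate.

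\begin{theorem}\label{thm:main}
For a matroid of rank $r$ and $1\leq k\leq j\leq r-k$,
\begin{equation}\label{eq:main}
\frac{W_j-\binom{r}{j}}{\binom{r-2}{j-1}}\ \ \geq\ \ \frac{W_k-\binom{r}{k}}{\binom{r-2}{k-1}}
\qquad\text{and}\qquad
\frac{W_j}{\binom{r}{j}}\ \ \geq\ \ \frac{W_k}{\binom{r}{k}}.
\end{equation}
\end{theorem}

The case $k=1$ of the first inequality is \ref{known:i}. The second inequality improves \ref{known:ii} by a factor that can be exponential in $r$. In rank $100$, for instance, it replaces $W_{50}\geq W_{25}$ by $W_{50}>400{,}000\cdot W_{25}$. Both inequalities are tight for Boolean matroids. The first is also tight for the direct sum of a line and a Boolean matroid, and hence for every rank and every number of points. In Section~\ref{sec:optimal} we show that it implies, together with the trivial bounds $W_k\geq\binom rk$, every valid affine inequality between two of $W_1,\dots,W_{r-1}$.

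The same growth holds for an arbitrary family of flats.

\begin{theorem}\label{thm:shadow}
Let $\cA$ be a set of flats of rank $k$ in a matroid of rank $r$, and let $k\leq j\leq r-k$. Then at least $|\cA|\cdot\binom{r}{j}\big/\binom{r}{k}$ flats of rank $j$ contain a member of $\cA$.
\end{theorem}

For Boolean matroids this is Sperner's shadow inequality, which is proved by counting incidences. That argument fails for general matroids, because a flat of rank $j$ can contain any number of flats of rank $k$.

Another consequence is that almost no flats lie far below the middle rank. The top-heavy inequalities by themselves allow the ranks to be spread uniformly over $\{0,\dots,r\}$.

\begin{corollary}\label{cor:tail}
Let $F$ be a uniformly random flat of a matroid of rank $r$. For every integer $0\leq k<r/2$,
\[
\mathbb{P}[\rank(F)\leq k]\ \leq\ 2^{-r}\sum_{i\leq k}\binom{r}{i}\ \leq\ \exp\left(-\frac{(r-2k)^2}{2r}\right).
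\]
\end{corollary}

We prove these statements in Section~\ref{sec:proofs}. All of them follow from a decomposition theorem. A \textbf{filter} in a partially ordered set is an upward closed subset.

\begin{theorem}\label{thm:decomp}
Let $\Sigma$ be a filter in the lattice of flats of a matroid of rank $r$. There are integers $a_1,\dots,a_N$ in $[0,r/2]$, and nonempty filters $\cU_i$ of subsets of $\{1,\dots,r-2a_i\}$, such that
\begin{equation}\label{eq:decomp}
\sum_{F\in\Sigma}t^{\rank(F)}\ =\ \sum_{i=1}^N\ t^{a_i}\sum_{T\in\cU_i}t^{|T|}.
\end{equation}
If $\Sigma$ consists of all flats, this can be done so that exactly one $a_i$ is zero, and its summand is $(1+t)^r$.
\end{theorem}

This describes the rank counts of filters completely as far as homogeneous linear inequalities are concerned; see Theorem~\ref{thm:cone}.

Our tool is Hodge theory for commuting operators of square zero. Let
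\[
R_n=\Q[y_1,\dots,y_n]/(y_1^2,\dots,y_n^2),\qquad \deg y_i=1.
\]
We call $\ell=\sum_i c_iy_i$ \textbf{positive} if every $c_i$ is a positive rational number. For $n=0$, the empty sum $\ell=0$ is positive.

\begin{definition}\label{def:polarized}
A \textbf{polarized module of weight $r$} over $R_n$ is a finite dimensional graded $R_n$-module $V=\bigoplus_{k\in\Z}V^k$ with a nondegenerate symmetric bilinear form $\langle\cdot,\cdot\rangle$. We require that every $y_i$ is self-adjoint, that $\langle V^k,V^j\rangle=0$ unless $k+j=r$, and that for every positive $\ell$ and every $k\leq r/2$:
\begin{itemize}[leftmargin=4em]
\item[(HL)] the map $\ell^{r-2k}:V^k\to V^{r-k}$ is bijective;
\item[(HR)] $(-1)^k\langle v,\ell^{r-2k}v\rangle>0$ for all nonzero $v\in V^k$ with $\ell^{r-2k+1}v=0$.
\end{itemize}
\end{definition}

By \cite{BHMPW20}, the flats of a matroid index a basis of a submodule of a polarized module. This is the one deep result that we use, and the top-heavy theorem follows from it by applying (HL) to a single $\ell$. We use the variables one at a time. If $y$ is one of them, then $y^2=0$, and we show that both $V/\ker y$ and $\ker y/\im y$ are polarized over the remaining variables. Repeating this breaks $V$ into Boolean lattices and breaks any submodule into filters.

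\subsection{Related work}

The idea of proving inequalities by placing an algebra inside a module with the hard Lefschetz property goes back to Bj\"orner and Ekedahl \cite{BE09}, and was brought to matroids in \cite{HW17}.

The step that removes a variable, Theorem~\ref{thm:remove}, is the square-zero case of known results in Hodge theory. These are the descent lemma and the structure of iterated weight filtrations, due to Cattani, Kaplan, and Schmid \cite{CKS86,CKS87}. See also the decomposition theorem for Lefschetz modules of Amini, Huh, and Larson \cite{AHL25}. We give a short direct proof over $\Q$.

For the whole intersection cohomology module of a matroid, our decomposition says that the $Z$-polynomial is $\gamma$-positive. This was proved by Ferroni, Matherne, Stevens, and Vecchi \cite{FMSV24}, using a deletion formula of Braden and Vysogorets \cite{BV20}. The Whitney numbers are the dimensions of a submodule, and the point of our construction is that it carries submodules along.

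An inequality of the same shape as the second one in \eqref{eq:main} holds for the $h$-numbers of balanced simplicial polytopes. It was proved by Juhnke-Kubitzke and Murai \cite{JM18} with a different argument.

\subsection{What remains open}

We do not determine all linear inequalities that involve three or more Whitney numbers of the full lattice of flats. The direct sums of lines and Boolean matroids in Section~\ref{sec:optimal} suggest a candidate: perhaps the palindromic polynomial of degree $r$ whose coefficients in degrees $k\leq r/2$ are the $W_k$ is always a nonnegative combination of the polynomials $t^a(1+t)^{r-2a}$. The first case that we cannot prove is $W_3\geq 2W_2-2W_1+2$ in rank six, where Theorem~\ref{thm:main} gives $W_3\geq(3W_2-5)/2$. Our results also do not decide whether $W_3^2\geq W_2W_4$ holds for all matroids.

\section{Preliminaries}\label{sec:prelim}

We write $[n]=\{1,\dots,n\}$. All vector spaces in Sections~\ref{sec:prelim}--\ref{sec:decomp} are finite dimensional over $\Q$, and all submodules are graded. The Hilbert series of a graded space is $\Hilb(V)=\sum_k \dim(V^k)\,t^k$. For linear operators we write $[x,x']=xx'-x'x$.

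Let $\cU$ be a filter of subsets of $[s]$, and let $u_i$ be the number of its members of size $i$. Counting pairs $T\subset T'$ in $\cU$ of sizes $i$ and $i+1$ gives $(s-i)u_i\leq(i+1)u_{i+1}$. Equivalently,
\begin{equation}\label{eq:sperner}
\frac{u_0}{\binom s0}\ \leq\ \frac{u_1}{\binom s1}\ \leq\ \cdots\ \leq\ \frac{u_s}{\binom ss}.
\end{equation}

\subsection{Matroids}

We follow the terminology of \cite{Oxl11}. A \textbf{flat} of a matroid $M$ is a set whose rank increases when any other element is added to it. The flats form a lattice under inclusion, whose join we denote by $\vee$. The flats of rank one are the \textbf{points}. Passing to the simplification of $M$ does not change this lattice, so we take $M$ to be simple, with points $1,\dots,n$.

The polynomial $W_M(t)=\sum_kW_kt^k$ is multiplicative under direct sums. Let $U_{s,m}$ denote the uniform matroid of rank $s$ on $m$ elements. The \textbf{Boolean} matroid $U_{s,s}$ has polynomial $(1+t)^s$, and the \textbf{line} $U_{2,m}$ has polynomial $1+mt+t^2$.

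The \textbf{graded M\"obius algebra} $\HH(M)$ has a basis element $y_F$ of degree $\rank(F)$ for each flat $F$, with multiplication
\[
y_Fy_G=\begin{cases}y_{F\vee G}&\text{if }\rank(F\vee G)=\rank(F)+\rank(G),\\ 0&\text{otherwise.}\end{cases}
\]
The elements $y_i=y_{\{i\}}$ have square zero, so every $\HH(M)$-module is an $R_n$-module. The following is the K\"ahler package for the intersection cohomology of a matroid, stated in the language of Definition~\ref{def:polarized}.

\begin{theorem}[{\cite[Theorem 1.6]{BHMPW20}}]\label{thm:IH}
Let $M$ be a simple matroid of rank $r$ on $[n]$. There is a graded $\HH(M)$-module $\IH(M)$, concentrated in degrees $0,\dots,r$, which contains $\HH(M)$ as a submodule, has $\dim\IH^0(M)=1$, and is a polarized module of weight $r$ over $R_n$.
\end{theorem}

In \cite{BHMPW20}, $\IH(M)$ is constructed between $\HH(M)$ and the augmented Chow ring of $M$, and the bilinear form is the Poincar\'e pairing of that ring. We need nothing else about the construction.

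\subsection{Polarized modules}\label{sec:sl2}

Let $V$ be polarized of weight $r$, and fix a positive $\ell$. For $k\leq r/2$, let $P^k$ be the kernel of $\ell^{r-2k+1}$ on $V^k$. Its elements are called \textbf{primitive}. Let $\theta$ be the operator that acts on $V^k$ as multiplication by $2k-r$.

We use the standard representation theory of $\sltwo$. Condition (HL) for $\ell$ is equivalent to the existence of an operator $\Lambda$ of degree $-1$ with $[\ell,\Lambda]=\theta$. The relations $[\theta,\ell]=2\ell$ and $[\theta,\Lambda]=-2\Lambda$ then hold by degree. So $\ell,\theta,\Lambda$ are the images of the standard basis $\mathsf e,\mathsf h,\mathsf f$ under a representation of $\sltwo$. Moreover, $V$ is the direct sum of the spaces $\ell^iP^k$ with $0\leq i\leq r-2k$.

The next lemma is a form of the K\"ahler identities. We include the proof to fix the signs.

\begin{lemma}\label{lem:kahler}
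There is a positive definite inner product on $V$, with the spaces $V^k$ mutually orthogonal, whose adjoint operation $x\mapsto x^*$ has the following properties. First, $\ell^*=\Lambda$. Second, if $y$ is one of the $y_i$ and $h=[y,\Lambda]$, then $h^*=h$ and
\begin{equation}\label{eq:kahler}
[\ell,h]=-2y,\qquad [\ell,y^*]=h,\qquad [\Lambda,h]=2y^*.
\end{equation}
\end{lemma}

\begin{proof}
Let $\sigma=\exp(\ell)\exp(-\Lambda)\exp(\ell)$. This is the action of $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)\in\mathrm{SL}_2(\Q)$. For $v\in P^k$ and $m=r-2k$, a computation in the $m$th symmetric power of the standard representation gives
\[
\sigma\left(\frac{\ell^iv}{i!}\right)=(-1)^i\frac{\ell^{m-i}v}{(m-i)!}.
\]
Let $\varepsilon$ act on $V^k$ as $(-1)^k$, and define $(u,u')=\langle u,\sigma\varepsilon u'\rangle$. Elements of different degrees are orthogonal for this form. So are $\ell^iv$ and $\ell^{i'}v'$ when $v\in P^k$, $v'\in P^{k'}$, $k\neq k'$, and $i+k=i'+k'$. Indeed, their product is a multiple of $\langle v,\ell^{r-k-k'}v'\rangle$, and $\ell^{r-k-k'}$ kills whichever of $v,v'$ has the larger degree. Finally, for $v,v'\in P^k$,
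\[
(\ell^iv,\ell^iv')=\frac{i!}{(m-i)!}\,(-1)^k\langle v,\ell^mv'\rangle.
\]
Thus the form is symmetric, and it is positive definite by (HR).

Suppose that $x$ has degree one and is self-adjoint for $\langle\cdot,\cdot\rangle$. Then
\[
x^*=\varepsilon\sigma^{-1}x\sigma\varepsilon=-\sigma^{-1}x\sigma,
\]
because $\sigma^{-1}x\sigma$ has degree $-1$. The corresponding conjugation in $\sltwo$ sends $\mathsf e$ to $-\mathsf f$. Hence $\ell^*=\Lambda$.

Now let $\sltwo$ act on $\End(V)$ by commutators. Since $[\ell,y]=0$ and $[\theta,y]=2y$, there is an equivariant linear map $\phi:\sltwo\to\End(V)$ with $\phi(\mathsf e)=y$. It is also equivariant for $\mathrm{SL}_2(\Q)$, so $y^*=-\sigma^{-1}y\sigma=\phi(\mathsf f)$. We also have $h=-[\Lambda,\phi(\mathsf e)]=\phi(\mathsf h)$. The identities \eqref{eq:kahler} are the images under $\phi$ of
\[
[\mathsf e,\mathsf h]=-2\mathsf e,\qquad [\mathsf e,\mathsf f]=\mathsf h,\qquad [\mathsf f,\mathsf h]=2\mathsf f.
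\]
Lastly, $h^*=[y,\Lambda]^*=[\ell,y^*]=h$.
\end{proof}

\section{Reduction to fewer variables}\label{sec:remove}

In this section $V$ is a polarized module of weight $r$ over $R_n$, with $n\geq1$, and $y=y_n$. Since $y^2=0$, we can form
\[
A=V/\ker y\qquad\text{and}\qquad B=\ker y/\im y.
\]
Both inherit a grading from $V$ and are modules over $R_{n-1}$, and $y$ acts on both as zero. We give them the bilinear forms
\[
\langle u,v\rangle_A=\langle u,yv\rangle\qquad\text{and}\qquad \langle u,v\rangle_B=\langle u,v\rangle.
\]
Since $y$ is self-adjoint, $\ker y$ and $\im y$ are each other's annihilators under $\langle\cdot,\cdot\rangle$. So both forms are well defined, symmetric, and nondegenerate. The operators $y_1,\dots,y_{n-1}$ are self-adjoint for both.

\begin{theorem}\label{thm:remove}
Over $R_{n-1}$, the module $A$ is polarized of weight $r-1$ and the module $B$ is polarized of weight $r$.
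\end{theorem}

Only (HL) and (HR) remain to be checked. Fix a positive $\ell_0\in R_{n-1}$ and put $\ell=\ell_0+y$. Then $\ell$ is positive in $R_n$, and it acts on $A$ and $B$ as $\ell_0$ does. Let $\theta$, $\Lambda$, $h$, and the inner product be those of Section~\ref{sec:sl2} for this $\ell$.

We represent $A$ and $B$ by subspaces of $V$. Let $\Delta=yy^*+y^*y$. As for any operator of square zero on an inner product space, $\Delta$ commutes with $y$ and $y^*$, and there is an orthogonal decomposition into graded subspaces
\begin{equation}\label{eq:hodge}
V=\im y^*\oplus\ker\Delta\oplus\im y,\qquad\text{with}\qquad \ker y=\ker\Delta\oplus\im y.
\end{equation}
Thus the natural maps $\im y^*\to A$ and $\ker\Delta\to B$ are isomorphisms of graded spaces. The next two lemmas put an action of $\sltwo$ on each of these subspaces.

\begin{lemma}\label{lem:clifford}
The operator $h$ anticommutes with $y$ and $y^*$, and $h^2=\Delta$. The operator $\Delta$ commutes with $\ell$ and $\Lambda$.
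\end{lemma}

\begin{proof}
Taking the commutator of $\Lambda$ with $y^2=0$ gives $hy+yh=0$. Its adjoint is $hy^*+y^*h=0$. Taking the commutator with $\Lambda$ once more and using \eqref{eq:kahler}, we get
\[
0=[\Lambda,hy+yh]=2y^*y-h^2-h^2+2yy^*.
\]
So $h^2=\Delta$. It follows that $[\ell,\Delta]=[\ell,h^2]=-2(yh+hy)=0$. Taking adjoints gives $[\Lambda,\Delta]=0$.
\end{proof}

Put $V'=\im\Delta=\im y^*\oplus\im y$. This space is preserved by $y,y^*,h,\ell,\Lambda$, and $\Delta$ is invertible on it. On $V'$, define the operators of degree one
\[
E=\Delta^{-1}hy\qquad\text{and}\qquad L=\ell-E.
\]

\begin{lemma}\label{lem:split}
We have $E^2=Ey=yE=0$, and $L$ commutes with $E$ and $y$. Both $L$ and $L^*$ preserve $\im y^*$, and on this subspace $[L,L^*]=\theta+1$.
\end{lemma}

\begin{proof}
The three products vanish because $y^2=0$ and $hy=-yh$. By \eqref{eq:kahler}, $[\ell,E]=-2\Delta^{-1}y^2=0$. Hence $L$ commutes with $E$ and $y$.

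Let $K=\Delta^{-1}(yy^*-y^*y)$. This operator acts as $1$ on $\im y$ and as $-1$ on $\im y^*$. We have $E^*=\Delta^{-1}y^*h$, so \eqref{eq:kahler} and Lemma~\ref{lem:clifford} give
\[
[\ell,E^*]=\Delta^{-1}(h^2-2y^*y)=K
\qquad\text{and}\qquad
[E,E^*]=\Delta^{-2}(hyy^*h-y^*h^2y)=K.
\]
Therefore $L$ commutes with $E^*$, and hence with $K=[E,E^*]$. Since $K^*=K$, the operator $L^*$ also commutes with $K$. So both preserve the eigenspace $\im y^*$. Finally, the adjoint of $[\ell,E^*]=K$ is $[E,\Lambda]=K$, and thus
\[
[L,L^*]=[L,\Lambda-E^*]=[L,\Lambda]=\theta-K.
\]
On $\im y^*$ this equals $\theta+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:remove}]
By Lemma~\ref{lem:clifford}, $\ker\Delta$ is an $\sltwo$-submodule of $V$. It therefore satisfies (HL) for $\ell$. Its primitive elements are primitive in $V$, so it also satisfies (HR). The isomorphism $\ker\Delta\to B$ commutes with $\ell$ and preserves the bilinear form. This proves the statement about $B$.

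Since $yE=0$, the isomorphism $\im y^*\to A$ takes the action of $L$ to the action of $\ell$. In degree $k$, the operator $\theta+1$ is multiplication by $2k-(r-1)$. So Lemma~\ref{lem:split} shows that $A$ satisfies (HL) with weight $r-1$.

For (HR), let $k\leq(r-1)/2$ and $m=r-2k\geq1$. A primitive element of $A^k$ is represented by some $v\in\im y^*$ of degree $k$ with $L^mv=0$. For a positive rational $c$, the element $\ell+cy$ is positive. On $V'$ it acts as $L+D$, where $D=E+cy$. By Lemma~\ref{lem:split}, $D$ commutes with $L$ and $D^2=0$. Hence
\[
(\ell+cy)^{m+1}v=L^{m+1}v+(m+1)DL^mv=0
\qquad\text{and}\qquad
(\ell+cy)^mv=mDL^{m-1}v.
\]
Applying (HR) in $V$ to $\ell+cy$ gives
\[
(-1)^k\langle v,(E+cy)L^{m-1}v\rangle\geq0.
\]
We divide by $c$ and let $c$ tend to infinity. Since $yL^{m-1}=y\ell^{m-1}$, the result is
\[
(-1)^k\langle v,\ell^{m-1}v\rangle_A\geq0.
\]
By (HL), the form $(u,v)\mapsto(-1)^k\langle u,\ell^{m-1}v\rangle_A$ is nondegenerate on $A^k$. For this form, $A^k$ is the orthogonal direct sum of its primitive part and $\ell A^{k-1}$. So the form is nondegenerate on the primitive part. We have just shown that it is positive semidefinite there, and hence it is positive definite.
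\end{proof}

\section{Boolean decomposition of flat counts}\label{sec:decomp}

We now apply Theorem~\ref{thm:remove} to each variable in turn. In the next statement, $S$ records the variables at which we pass to $A$. A submodule has two natural images in $A$, one contained in the other, and $T$ records the variables at which we take the larger one.

\begin{theorem}\label{thm:module}
Let $V$ be a polarized module of weight $r$ over $R_n$. To every submodule $U\subseteq V$ and all sets $T\subseteq S\subseteq[n]$ one can assign a nonnegative integer $d_U(S,T)$, equal to zero unless $r-|S|$ is even, so that:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item\label{mod:1} $\displaystyle\Hilb(U)=\sum_{S\subseteq[n]}t^{(r-|S|)/2}\sum_{T\subseteq S}d_U(S,T)\,t^{|T|}$;
\item\label{mod:2} $d_U(S,T)\leq d_{U'}(S,T')$ whenever $U\subseteq U'$ and $T\subseteq T'\subseteq S$;
\item\label{mod:3} $d_V(S,T)$ does not depend on $T$.
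\end{enumerate}
\end{theorem}

\begin{proof}
We use induction on $n$, for all integers $r$ at once. If $n=0$, then (HL) for $\ell=0$ forces $V^k=0$ for $k\neq r/2$. So we may take $d_U(\emptyset,\emptyset)=\dim U$.

Let $n\geq1$, and let $y$, $A$, $B$ be as in Section~\ref{sec:remove}. Multiplication by $y$ gives an isomorphism $A\to\im y$ that raises degrees by one. Given a submodule $U\subseteq V$, define
\begin{align*}
U_-&=\text{the image of $U$ in $A$},\\
U_0&=\text{the image of $U\cap\ker y$ in $B$},\\
U_+&=\{v\in A: yv\in U\}.
\end{align*}
These are $R_{n-1}$-submodules, and each of them can only grow when $U$ grows. Since $yU\subseteq U$, we have $U_-\subseteq U_+$. The chain $U\supseteq U\cap\ker y\supseteq U\cap\im y\supseteq0$ has successive quotients $U_-$, $U_0$, and $yU_+$. Therefore
\begin{equation}\label{eq:three}
\Hilb(U)=\Hilb(U_-)+\Hilb(U_0)+t\Hilb(U_+).
\end{equation}

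By Theorem~\ref{thm:remove}, the induction hypothesis applies to $A$ with weight $r-1$ and to $B$ with weight $r$. For $T\subseteq S\subseteq[n-1]$, set
\begin{align*}
d_U(S,T)&=d_{U_0}(S,T),\\
d_U(S\cup\{n\},T)&=d_{U_-}(S,T),\\
d_U(S\cup\{n\},T\cup\{n\})&=d_{U_+}(S,T).
\end{align*}
Since $(r-1)-|S|=r-|S\cup\{n\}|$, the parity condition is preserved, and \ref{mod:1} follows from \eqref{eq:three}. For $U\subseteq U'$ we have
\[
U_0\subseteq U'_0,\qquad U_-\subseteq U'_-\subseteq U'_+,\qquad U_+\subseteq U'_+,
\]
and these inclusions give \ref{mod:2}. Finally, $V_-=V_+=A$ and $V_0=B$, which gives \ref{mod:3}.
\end{proof}

\begin{remark}
For $U=V$, the theorem writes $\Hilb(V)$ as a nonnegative combination of the polynomials $t^a(1+t)^{r-2a}$. For $V=\IH(M)$, this is the $\gamma$-positivity theorem of \cite{FMSV24} mentioned in the introduction.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:decomp}]
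Let $V=\IH(M)$, as in Theorem~\ref{thm:IH}, and let $U$ be the span of the elements $y_F$ with $F\in\Sigma$. Each product $y_iy_F$ is either zero or equal to $y_G$ for a flat $G\supseteq F$. So $U$ is a submodule of $V$, and $\Hilb(U)$ is the left side of \eqref{eq:decomp}.

Apply Theorem~\ref{thm:module}. Since $V$ vanishes in negative degrees, \ref{mod:1} and \ref{mod:3} show that $d_V(S,T)=0$ when $|S|>r$. By \ref{mod:2}, the same is true of $d_U$. For each $S$ and each integer $b\geq1$, the family
\[
\cU_{S,b}=\{T\subseteq S: d_U(S,T)\geq b\}
\]
is a filter of subsets of $S$, again by \ref{mod:2}. Each $T\subseteq S$ lies in exactly $d_U(S,T)$ of these filters. Thus \ref{mod:1} gives \eqref{eq:decomp}, with one summand for each nonempty $\cU_{S,b}$ and with shift $a=(r-|S|)/2$.

Now suppose that $\Sigma$ contains every flat, so that $U^0=V^0$ is one dimensional. Comparing constant terms in \ref{mod:1} gives
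\[
\sum_{|S|=r}d_U(S,\emptyset)=\sum_{|S|=r}d_V(S,\emptyset)=1.
\]
By \ref{mod:2} and \ref{mod:3} we also have $d_U(S,\emptyset)\leq d_U(S,T)\leq d_V(S,\emptyset)$ for all $T\subseteq S$. Hence $d_U(S,\cdot)$ is identically one for a single set $S$ of size $r$, and identically zero for the others. So there is exactly one summand with $a=0$, and it equals $(1+t)^r$.
\end{proof}

\section{Proof of binomial growth}\label{sec:proofs}

It remains to examine one summand of \eqref{eq:decomp}. By a \textbf{piece of shift $a$} we mean a polynomial
\[
\sum_i x_it^i=t^a\sum_{T\in\cU}t^{|T|},
\]
where $0\leq a\leq r/2$ and $\cU$ is a nonempty filter of subsets of $[r-2a]$.

\begin{lemma}\label{lem:piece}
Let $0\leq b\leq k\leq j\leq r-k$. Every piece of shift at least $b$ satisfies $x_j\geq\rho_b\,x_k$, where
\[
\rho_b=\binom{r-2b}{j-b}\Big/\binom{r-2b}{k-b}.
\]
\end{lemma}

\begin{proof}
Let $a\geq b$ be the shift. If $a>k$, then $x_k=0$ and there is nothing to prove. Otherwise $a\leq k\leq j\leq r-a$, and \eqref{eq:sperner} gives $x_j\geq\rho_ax_k$. So it suffices to show that $\rho_0\leq\rho_1\leq\dots\leq\rho_k$. For $0\leq a<k$, the identity $\binom{s-2}{i-1}=\frac{i(s-i)}{s(s-1)}\binom si$ gives
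\[
\frac{\rho_{a+1}}{\rho_a}=\frac{(j-a)(r-j-a)}{(k-a)(r-k-a)}.
\]
This is at least one, because $z\mapsto(z-a)(r-z-a)$ is concave and takes the same value at $z=k$ and at $z=r-k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:decomp}, $W_M(t)-(1+t)^r$ is a sum of pieces of shift at least one. Summing Lemma~\ref{lem:piece} with $b=1$ over these pieces gives the first inequality. Summing it with $b=0$ over all pieces of $W_M(t)$ gives the second.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:shadow}]
Let $\Sigma$ be the filter of flats that contain a member of $\cA$. Its flats of rank $k$ are exactly the members of $\cA$. Apply Theorem~\ref{thm:decomp} to $\Sigma$, and sum Lemma~\ref{lem:piece} with $b=0$ over the pieces.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tail}]
Let $X_s$ be the number of heads in $s$ tosses of a fair coin. Consider a piece of shift $a$, and put $s=r-2a$ and $m=k-a$, so that $m<s/2$. By \eqref{eq:sperner}, the coefficient $x_{a+i}$ is $\binom si$ times a nondecreasing function of $i\in\{0,\dots,s\}$. Hence
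\[
\sum_{i\leq k}x_i\ \leq\ \mathbb{P}[X_s\leq m]\cdot\sum_ix_i.
\]
For every integer $m<s/2$, conditioning on the last two tosses gives
\[
\mathbb{P}[X_{s+2}\leq m+1]-\mathbb{P}[X_s\leq m]=\tfrac14\bigl(\mathbb{P}[X_s=m+1]-\mathbb{P}[X_s=m]\bigr)\geq0.
\]
Using this $a$ times shows that $\mathbb{P}[X_{r-2a}\leq k-a]\leq\mathbb{P}[X_r\leq k]$. Summing over the pieces of $W_M(t)$ proves the first inequality. The second is Hoeffding's inequality for $X_r$.
\end{proof}

\section{Optimality}\label{sec:optimal}

We finish by proving the two completeness statements from the introduction. The examples are direct sums of uniform matroids. For $0\leq a\leq r/2$ and $m\geq2$, let $M_{a,m}$ be the direct sum of $a$ lines $U_{2,m}$ and a Boolean matroid of rank $r-2a$. As $m\to\infty$, coefficient by coefficient,
\begin{equation}\label{eq:example}
W_{M_{a,m}}(t)=(1+mt+t^2)^a(1+t)^{r-2a}=m^a\,t^a(1+t)^{r-2a}+O(m^{a-1}).
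\end{equation}

\begin{theorem}\label{thm:cone}
For real numbers $c_0,\dots,c_r$, the following are equivalent:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item\label{cone:1} $\sum_{F\in\Sigma}c_{\rank(F)}\geq0$ for every filter $\Sigma$ of flats in every matroid of rank $r$;
\item\label{cone:2} $\sum_{i=s}^{r-2a}\binom{r-2a}{i}c_{a+i}\geq0$ for all integers $0\leq a\leq r/2$ and $0\leq s\leq r-2a$.
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose that \ref{cone:1} holds, and apply it to the flats of rank at least $a+s$ in $M_{a,m}$. Dividing by $m^a$ and letting $m\to\infty$ gives \ref{cone:2}, by \eqref{eq:example}.

Conversely, \eqref{eq:sperner} shows that every piece of shift $a$ is a nonnegative combination of the polynomials $t^a\sum_{i\geq s}\binom{r-2a}{i}t^i$ with $0\leq s\leq r-2a$. So \ref{cone:2} and Theorem~\ref{thm:decomp} imply \ref{cone:1}.
\end{proof}

\begin{theorem}\label{thm:two}
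Let $1\leq k<j\leq r-1$. Put $\rho=\binom{r-2}{j-1}\big/\binom{r-2}{k-1}$ if $j\leq r-k$, and $\rho=0$ otherwise. As $M$ ranges over all matroids of rank $r$, the closed convex hull of the points
\[
\left(W_k-\tbinom rk,\ W_j-\tbinom rj\right)
\]
is the cone $\{(p,q)\in\R^2: p\geq0,\ q\geq\rho p\}$.
\end{theorem}

\begin{proof}
The subsets of a basis span distinct flats, so both coordinates are nonnegative. Together with Theorem~\ref{thm:main}, this shows that all the points lie in the cone.

The Boolean matroid gives the origin. It is therefore enough to find, for each of the two extreme rays of the cone, a sequence of points tending to infinity whose directions converge to that ray. The matroids $U_{r,m}$ have $W_i=\binom mi$ for $i<r$, and they give the direction $(0,1)$. For the direction $(1,\rho)$ there are three cases.

If $j\leq r-k$, we use $M_{1,m}$. Its polynomial is $(1+t)^r+(m-2)\,t(1+t)^{r-2}$, so the corresponding points lie on the ray itself.

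If $j>r-k$ and $k\leq r/2$, we use $M_{k,m}$. By \eqref{eq:example}, $W_k$ has order $m^k$, while $W_j=O(m^{k-1})$.

If $k>r/2$, we use the direct sum of $r-k-1$ lines $U_{2,m}$ and the matroid $U_{2k-r+2,m}$. This sum has rank $r$. Each summand has more hyperplanes than flats of any other rank, by a factor of order at least $m$. Choosing a hyperplane in every summand gives a flat of rank $k$. So again $W_k$ has order $m^k$, while $W_j=O(m^{k-1})$.
\end{proof}

\begin{thebibliography}{BHMPW20}
\small

\bibitem[AHL25]{AHL25}
O.~Amini, J.~Huh, and M.~Larson.
A decomposition theorem for Lefschetz modules.
Preprint, 2025.

\bibitem[ALOV24]{ALOV24}
N.~Anari, K.~Liu, S.~Oveis Gharan, and C.~Vinzant.
Log-concave polynomials III: Mason's ultra-log-concavity conjecture for independent sets of matroids.
\emph{Proc. Amer. Math. Soc.} 152 (2024). arXiv:1811.01600.

\bibitem[BE09]{BE09}
A.~Bj\"orner and T.~Ekedahl.
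On the shape of Bruhat intervals.
\emph{Ann. of Math.} 170 (2009), 799--817.

\bibitem[BH20]{BH20}
P.~Br\"and\'en and J.~Huh.
Lorentzian polynomials.
\emph{Ann. of Math.} 192 (2020), 821--891.

\bibitem[BHMPW20]{BHMPW20}
T.~Braden, J.~Huh, J.~P. Matherne, N.~Proudfoot, and B.~Wang.
Singular Hodge theory for combinatorial geometries.
arXiv:2010.06088.

\bibitem[BV20]{BV20}
T.~Braden and A.~Vysogorets.
Kazhdan--Lusztig polynomials of matroids under deletion.
\emph{Electron. J. Combin.} 27 (2020).

\bibitem[CKS86]{CKS86}
E.~Cattani, A.~Kaplan, and W.~Schmid.
Degeneration of Hodge structures.
\emph{Ann. of Math.} 123 (1986), 457--535.

\bibitem[CKS87]{CKS87}
E.~Cattani, A.~Kaplan, and W.~Schmid.
$L^2$ and intersection cohomologies for a polarizable variation of Hodge structure.
\emph{Invent. Math.} 87 (1987), 217--252.

\bibitem[dBE48]{dBE48}
N.~G. de Bruijn and P.~Erd\H{o}s.
On a combinatorial problem.
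\emph{Indag. Math.} 10 (1948), 421--423.

\bibitem[DLLW26]{DLLW26}
A.~Divoux, M.~Larson, C.~Lowen, and S.~Wang.
Matroid flat counts can have many peaks.
arXiv:2608.07342.

\bibitem[DLM26]{DLM26}
Y.~Dong, Y.~Liu, and J.~Mao.
A weighted inequality for matroid flats and log-concavity of Whitney numbers.
arXiv:2610.29893.

\bibitem[DW74]{DW74}
T.~A. Dowling and R.~M. Wilson.
The slimmest geometric lattices.
\emph{Trans. Amer. Math. Soc.} 196 (1974), 203--215.

\bibitem[DW75]{DW75}
T.~A. Dowling and R.~M. Wilson.
Whitney number inequalities for geometric lattices.
\emph{Proc. Amer. Math. Soc.} 47 (1975), 504--512.

\bibitem[FMSV24]{FMSV24}
L.~Ferroni, J.~P. Matherne, M.~Stevens, and L.~Vecchi.
Hilbert--Poincar\'e series of matroid Chow rings and intersection cohomology.
\emph{Adv. Math.} 449 (2024).

\bibitem[HW17]{HW17}
J.~Huh and B.~Wang.
Enumeration of points, lines, planes, etc.
\emph{Acta Math.} 218 (2017), 297--317.

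\bibitem[JM18]{JM18}
M.~Juhnke-Kubitzke and S.~Murai.
Balanced generalized lower bound inequality for simplicial polytopes.
\emph{Selecta Math.} 24 (2018), 1677--1689.

\bibitem[Lar26]{Lar26}
M.~Larson.
Counterexamples to two conjectures about matroids.
arXiv:2607.02208.

\bibitem[Mas72]{Mas72}
J.~H. Mason.
Matroids: unimodal conjectures and Motzkin's theorem.
In \emph{Combinatorics (Oxford, 1972)}, 207--220.

\bibitem[Oxl11]{Oxl11}
J.~Oxley.
\emph{Matroid Theory}, second edition.
Oxford University Press, 2011.

\bibitem[Rot71]{Rot71}
G.-C. Rota.
Combinatorial theory, old and new.
In \emph{Actes du Congr\`es International des Math\'ematiciens (Nice, 1970)}, vol.~3, 229--233.

\end{thebibliography}

\end{document}
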